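\documentclass[oneside,a4paper,11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}

\def\PP{\mathbb{P}}
\def\EE{\mathbb{E}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\NN{\mathbb{N}}
\def\DD{\mathbb{D}}
\def\FF{\mathcal{F}}
\def\ind{{\bf 1}}
\def\dd{\mathrm{d}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\title[Exact persistence asymptotics]{Exact persistence asymptotics for random walks in random scenery and for Gaussian sums}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60G50, 60G10, 60G15, 60G22, 60K37}
\keywords{Long-range dependence, Persistence, Random scenery, Random walk, Ratio limit theorem}

\begin{document}

\begin{abstract}
For two classes of discrete-time processes, we prove that the probability of staying below a fixed level is asymptotic to a constant times the increment of the expected maximum. The first class consists of all random walks in random scenery on $\ZZ^d$ whose scenery is centered with finite variance; nothing is assumed about the walk. The second contains all sums of stationary Gaussian sequences whose variance is regularly varying with index $2H\in(0,2)$; the correlations may have any sign.
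\end{abstract}

\maketitle

\section{Introduction and main results}
\subsection{Introduction}
Let $Z=(Z_k)_{k\ge0}$ be a centered process with stationary increments and $Z_0=0$. The persistence problem asks how fast $\PP[Z_T^*\le a]$ tends to zero, where $Z_T^*:=\max_{k=1,\ldots,T}Z_k$; see \cite{AS} for a survey. Put
$$
m_T:=\EE\Big[\max_{k=0,\ldots,T}Z_k\Big],\qquad g_T:=m_T-m_{T-1}.
$$
Our aim is to show that the limit
\begin{equation}\label{eq:main}
U(a):=\lim_{T\to\infty}\frac{\PP[Z_T^*\le a]}{g_T},\qquad a\in\RR,
\end{equation}
exists and is non-trivial for random walks in random scenery and for sums of stationary Gaussian sequences.

Aurzada and Guillotin-Plantard \cite{AG} found the persistence exponents of these two models, for Gaussian scenery and for non-negative correlations, respectively. Their bounds lose a factor $e^{-c\sqrt{\log T}}$ from below and a power of $\log T$ from above. Aurzada, Guillotin-Plantard and P\`ene \cite{AGP} weakened the assumptions and proved an upper bound of the right order. Their lower bound has the right order for bounded increments. Otherwise it loses a factor that depends on the tail of $Z_1$ and equals $\sqrt{\log T}$ in the Gaussian case. Exact asymptotics were known for skip-free processes at level $-1$ and for certain functionals of Markov chains \cite{AGP,LS}. For fractional Brownian motion, Molchan's exponent \cite{Mol} was recently sharpened to exact asymptotics, by M\"onch \cite{Mo} for $H<1/2$ and by Hashorva and Novikov \cite{HN} for all $H$. These two works rely on self-similarity and on the explicit covariance, neither of which is available here.

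The results are stated in Sections~\ref{sec:resrwrs}--\ref{sec:resfurther}. Section~\ref{sec:max} recalls how $g_T$ is related to persistence, and Sections~\ref{sec:rwrs}--\ref{sec:further} contain the proofs. We write $\asymp$ for two-sided bounds up to positive constants.

\subsection{Random walks in random scenery}\label{sec:resrwrs}
Let $S_n=X_1+\ldots+X_n$ be a random walk with i.i.d.\ steps in $\ZZ^d$, and let $\xi=(\xi_x)_{x\in\ZZ^d}$ be i.i.d.\ real random variables independent of $S$. The random walk in random scenery (RWRS) and the truncated Green function are
$$
Z_n:=\sum_{i=1}^n\xi_{S_i},\qquad G_n:=\sum_{k=0}^{n-1}\PP[S_k=0].
$$

\begin{thm}\label{thm:rwrs}
Let $S$ be any random walk in $\ZZ^d$, and assume $\EE[\xi_0]=0$ and $\EE[\xi_0^2]=1$. Then $g_T\asymp\sqrt{G_T/T}$, and the limit \eqref{eq:main} exists and is finite for every $a\in\RR$. It is positive if and only if $\PP[\xi_0\le a]>0$, in particular for all $a\ge0$.
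\end{thm}

For the walks considered in \cite[Theorems 1 and 2]{AG} this reads as follows.

\begin{coro}\label{cor}
Let $\xi$ be as in Theorem~\ref{thm:rwrs} and let $\PP[\xi_0\le a]>0$.
\begin{itemize}
\item[(i)] If $d=1$ and $X_1$ is centered and in the normal domain of attraction of a strictly stable law of index $\alpha\in(1,2]$, then
$$\PP[Z_T^*\le a]\sim U(a)\Big(1-\frac1{2\alpha}\Big)\EE\Big[\sup_{t\in[0,1]}\Delta_t\Big]\,T^{-1/(2\alpha)},$$
where $\Delta$ is the Kesten-Spitzer limit of $(n^{-1+1/(2\alpha)}Z_{[nt]})_{t\ge0}$.
\item[(ii)] If $d=2$ and $S$ is centered and aperiodic in the sense of \cite{Sp}, with finite non-singular covariance matrix $\Sigma$, then
$$\PP[Z_T^*\le a]\sim U(a)\big(2\pi^2\sqrt{\det\Sigma}\big)^{-1/2}\sqrt{(\log T)/T}.$$
\item[(iii)] If $S$ is transient, then $\PP[Z_T^*\le a]\sim U(a)\sqrt{(2G_\infty-1)/(2\pi T)}$.
\end{itemize}
\end{coro}

The moment assumption in Theorem~\ref{thm:rwrs} cannot be weakened. Take $S_n=n$ and any integrable, symmetric, continuous scenery with infinite variance. Then $\PP[Z_T^*\le0]\sim(\pi T)^{-1/2}$ by Sparre Andersen's theorem, while $\sqrt T g_T=\EE[Z_T^+]/\sqrt T\to\infty$ by Kac's formula.

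The proof has two parts. We first extend the counting of records in \cite{AGP} to moving boundaries and obtain estimates that are sharp on every scale. We then show that the measures $\PP/g_T$, restricted to persistent paths, have only one limit point. The limit is a $\sigma$-finite measure in the spirit of \cite{NRY}. Its uniqueness comes from a gluing argument modelled on those of critical percolation \cite{K86}.

\subsection{Sums of stationary sequences}\label{sec:resgauss}
Now let $(X_i)_{i\ge1}$ be a centered stationary Gaussian sequence with variance one, and put $Z_n:=X_1+\ldots+X_n$ and $\sigma_n^2:=\EE[Z_n^2]$. We assume that, for some $\eps\in(0,1/2]$ and $C<\infty$,
\begin{equation}\label{eq:potter}
C^{-1}(k/j)^{\eps}\le \sigma_k/\sigma_j\le C(k/j)^{1-\eps},\qquad 1\le j\le k.
\end{equation}
By Potter's bounds, this is the case if
\begin{equation}\label{eq:lrd}
\sigma_n^2\sim n^{2H}\ell(n)\qquad\text{with $H\in(0,1)$ and $\ell$ slowly varying.}
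\end{equation}

\begin{thm}\label{thm:gauss}
Under \eqref{eq:potter} we have $g_T\asymp\sigma_T/T$, and the limit \eqref{eq:main} exists in $(0,\infty)$ for every $a\in\RR$. Under \eqref{eq:lrd},
$$
\PP[Z_T^*\le a]\sim U(a)\,H\,\EE\Big[\sup_{t\in[0,1]}B^H_t\Big]\,T^{-(1-H)}\sqrt{\ell(T)},
$$
where $B^H$ is standard fractional Brownian motion.
\end{thm}

This includes the range $H<1/2$ conjectured in \cite{AG}. (The factor $\ell(T)$ written there should be $\sqrt{\ell(T)}$, as in \cite{AGP}.) Under \eqref{eq:lrd} alone, \cite{AGP} gives the upper bound for $a<0$, and the lower bound for $a\ge0$ up to a factor $\sqrt{\log T}$; the passage between levels is studied further in \cite{AB}. For fractional Gaussian noise, the convergence of the ratio of the persistence probabilities at two positive levels follows, with a rate, from \cite[Lemma 2.4]{HN}. Our proofs give no rate, and in neither model do they give a closed formula for $U$.

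\subsection{Quantities related to the persistence probability}\label{sec:resfurther}
Let $\tau_T$ be the first time at which $Z$ attains its maximum over $\{0,\ldots,T\}$. In \cite[Theorem 4]{AG}, $\PP[\tau_T<l]$ is determined up to a factor $T^{o(1)}$ when $l=T^{o(1)}$. For RWRS we obtain its order for all $l$.

\begin{thm}\label{thm:further}
In the setting of Theorem~\ref{thm:rwrs}, uniformly in $1\le l\le T$,
$$\PP[\tau_T<l]\asymp\sqrt{\frac{l\,G_T}{T\,G_l}}.$$
Moreover, if $U(a)>0$, the finite-dimensional distributions of $Z$ given $Z_T^*\le a$ converge as $T\to\infty$.
\end{thm}

\section{Relation to the expected maximum}\label{sec:max}
The following lemma is known, see \cite[Theorem 1]{LS} and \cite[Section 2]{AGP}.

\begin{lem}\label{lem:max}
Let $Z$ be centered with stationary increments. Then $g_n=\EE[(-Z_n^*)^+]$, so $g_n$ is non-increasing. If $m_k/m_j\ge c(k/j)^\eps$ for some $c,\eps>0$ and all $1\le j\le k$, then $g_n\asymp m_n/n$. If $m_n$ is regularly varying with index $H>0$, then $g_n\sim Hm_n/n$.
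\end{lem}

\begin{proof}
We have $\EE[Z_n^*]=\EE[Z_1]+m_{n-1}=m_{n-1}$ and $\max_{0\le k\le n}Z_k=Z_n^*+(-Z_n^*)^+$. This proves the identity. By monotonicity,
$$\frac{m_k-m_n}{k-n}\le g_n\le\frac{m_n-m_j}{n-j},\qquad 0\le j<n<k.$$
For the second claim take $j=0$ and $k$ a large multiple of $n$. For the third take $j=[(1-\delta)n]$ and $k=[(1+\delta)n]$, and let $n\to\infty$, then $\delta\to0$.
\end{proof}

Both classes of processes are stable under $Z\mapsto-Z$, and {\it from now on we work with $-Z$ in place of $Z$}. Thus we put
$$
I_n:=\min_{1\le k\le n}Z_k,\qquad J_n:=\min_{0\le k\le n}Z_k,\qquad m_n=-\EE[J_n],\qquad g_n=\EE[I_n^+],
$$
and we study $\PP[I_n\ge x]/g_n$. Note that $\{I_n\ge-a\}=\{J_n\ge-a\}$ for $a\ge0$. We write $\DD:=\{1,2,4,\ldots\}$. The positive constants $c,C$ may change from line to line; unless stated otherwise they depend only on the model.

\section{Proof of Theorem~\ref{thm:rwrs}}\label{sec:rwrs}
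If $S\equiv0$, then $Z_n=n\xi_0$ and Theorems~\ref{thm:rwrs} and~\ref{thm:further} are obvious. We exclude this case.

\subsection{Verification of Lemma~\ref{lem:max} for RWRS}
Put $s_n:=\sqrt{nG_n}$ and $u_n:=\sqrt{n/G_n}$, so that $s_nu_n=n$ and $s_n=u_nG_n$. By the Markov property, the expected number of visits to a given site during $n$ consecutive times is at most $G_n$, whatever the past.

\begin{lem}\label{lem:green}
For $1\le l\le k$,
$$(k/l)^{1/2}\le s_k/s_l\le C(k/l)^{3/4},\qquad c(k/l)^{1/4}\le u_k/u_l\le(k/l)^{1/2}.$$
\end{lem}

\begin{proof}
It suffices to show $G_k\le C\sqrt{k/l}\,G_l$. We may assume that $X_1$ is not deterministic, since otherwise $G_n\equiv1$. Kesten's concentration inequality (\cite{K69}, see also \cite{PY}) implies that a sum of $j$ i.i.d.\ discrete real variables with largest atom $q<1$ has no atom larger than $Cq/\sqrt{j(1-q)}$. The same holds in $\ZZ^d$, which embeds in $\RR$ as a group.

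Let $\zeta_t$ be geometric on $\{1,2,\ldots\}$ with mean $t$ and independent of $S$, and let $q_n$ be the largest atom of $S_{\zeta_n}$. Cutting time into blocks of length $n$ gives $q_n\le CG_n/n$. Splitting off the first step gives $q_n\le q_1<1$ and $q_n\ge q_1\PP[S_{\zeta_n-1}=0]\ge cG_n/n$. Now $S_{\zeta_k}$ is distributed as a sum of $\zeta_{k/l}$ independent copies of $S_{\zeta_l}$. Hence $q_k\le Cq_l\,\EE[\zeta_{k/l}^{-1/2}]\le Cq_l\sqrt{l/k}$.
\end{proof}

We use this lemma without further mention. Let
$$N_n(x):=\sum_{i=1}^n\ind_{S_i=x},\qquad R_n:=\{S_1,\ldots,S_n\},\qquad V_n:=\sum_xN_n(x)^2.$$
For integers $p\ge1$,
\begin{equation}\label{eq:mom}
\EE[N_n(x)^p]\le p!\,G_n^p\,\PP[x\in R_n],\qquad \EE|R_n|\le2u_n^2,\qquad \|V_n\|_2\le Cs_n^2.
\end{equation}
The first bound follows by ordering the $p$ visiting times. The second follows by summing $\EE[N_{2n}(x)]\ge G_n\PP[x\in R_n]$ over $x$. The third is Minkowski's inequality applied to $V_n\le2\sum_{i\le n}\#\{j\in[i,n]:S_j=S_i\}$.

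We view the RWRS as the random sequence $\omega=(X_i,Z_i-Z_{i-1})_{i\ge1}$ in $\ZZ^d\times\RR$, with natural filtration $(\FF_l)$ and shift $\theta$. If $t$ is a finite stopping time of the walk, then $\theta^t\omega$ has law $\PP$ and is independent of the walk up to time $t$.

Given $S$, increasing functions of $\xi$ are positively correlated, by Harris' inequality \cite{Har}. If $A\in\FF_l$ and $B$ are increasing in $\xi$, then $\PP[A|S]$ and $\PP[\theta^{-l}B|S]$ depend on disjoint sets of steps, so
\begin{equation}\label{eq:assoc}
\PP[A\cap\theta^{-l}B]\ge\PP[A]\,\PP[B].
\end{equation}
We also need a maximal inequality of Newman and Wright \cite{NW}. If the $\eta_x$ are centered, independent, and independent of $S$, and $Y_k=\sum_x\eta_xN_k(x)$, then for $p>1$
\begin{equation}\label{eq:doob}
\EE\Big[\max_{k\le n}|Y_k|^p\,\Big|\,S\Big]\le\Big(\frac p{p-1}\Big)^p\,\EE\big[|Y_n|^p\,\big|\,S\big].
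\end{equation}
Indeed, let $t$ be the first time that $Y$ exceeds $y>0$. Harris' inequality gives $\EE[Y_{j+1}-Y_j;t\le j|S]\ge0$. Hence $y\PP[t\le n|S]\le\EE[Y_n;t\le n|S]$, and Doob's argument applies to $Y$ and to $-Y$.

Put $\Omega_n:=2\max_{k\le n}|Z_k|$. Split $\xi_x$ into a bounded centered part and a centered part of small variance. Applying \eqref{eq:doob} and \eqref{eq:mom} to these parts, with $p=4$ and $p=2$ respectively, shows that
\begin{equation}\label{eq:ui}
(\Omega_n^2/s_n^2)_{n\ge1}\quad\text{is uniformly integrable.}
\end{equation}
Next, let
$$\mathcal W_l(\Lambda):=\Big\{|R_l|\le\Lambda u_l^2,\ \max_xN_l(x)\le s_lu_l^{-1/8}\Big\}.$$
By \eqref{eq:mom} with $p=4$, the second condition fails with probability at most $Cu_l^{-3/2}$. On $\mathcal W_l(\Lambda)$ we have $V_l\ge l^2/|R_l|\ge s_l^2/\Lambda$, so the weights $N_l(x)/\sqrt{V_l}$ are uniformly small. By Lindeberg's theorem, for every $\lambda>0$ and all large $l$,
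\begin{equation}\label{eq:clt}
\PP[Z_l\ge\lambda s_l\,|\,S]\ge c(\lambda,\Lambda)>0\qquad\text{on }\mathcal W_l(\Lambda).
\end{equation}
Taking $\Lambda=4$, we find $c_0>0$ with $\PP[Z_l\ge2c_0s_l]\ge c_0$ for all $l\ge1$. The same holds for $-Z$. Thus $m_n\asymp s_n$, and Lemma~\ref{lem:max} gives
$$g_n\asymp1/u_n.$$
In the three cases of Corollary~\ref{cor}, the functional limit theorems of \cite{KS,Bo,Sp} (recalled in \cite[Section 1.2]{AG}) and \eqref{eq:ui} give the asymptotics of $m_n$. So the corollary follows from Theorem~\ref{thm:rwrs} and Lemma~\ref{lem:max}.

\subsection{Proof of the upper bound}
We need the upper bound for the moving boundaries
$$
b_l(k):=s_{k\vee l}\Big(\frac l{k\vee l}\Big)^{1/16},\qquad k\ge0,\ l\ge1.
$$
They are non-decreasing in $k$, satisfy $b_l(2k)\le Cb_l(k)$, and $b_L\ge(L/l)^{1/16}b_l$ for $L\ge l$. In particular, a constant factor in front of $b_l$ can be absorbed by multiplying $l$ by a constant. For a given horizon $n$ put
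$$A_l:=\{Z_k\ge-b_l(k)\text{ for }0\le k\le n\}\supset\{J_n\ge-s_l\}.$$

\begin{lem}\label{lem:window}
For all $l,n\ge1$ and all $E\in\sigma(X_1,\ldots,X_l)$,
$$
\text{\rm(a)}\quad\PP\Big[\bigcup_{0\le t<l}\theta^{-t}A_l\Big]\le C\frac{u_l}{u_n},\qquad\qquad
\text{\rm(b)}\quad\PP[E\cap A_l]\le C\,\PP[E]^{1/2}\frac{u_l}{u_n}.
$$
\end{lem}

\begin{proof}
For an integer $L\ge1$ and $\delta>0$ let
$$\varphi(i):=\delta g_{L+i}\Big(\frac L{L+i}\Big)^{1/16},\qquad f(k):=\sum_{0\le i<k}\varphi(i).$$
Then $\varphi$ is non-increasing, so $f$ is subadditive. Moreover,
\begin{equation}\label{eq:phi}
\sum_{K\in\DD}\varphi([K/2])\,u_K\le C\delta,\qquad f(k)\ge c\delta\, b_L(k)\quad\text{for }k\ge L.
\end{equation}
The constants here and in Steps 1 and 2 do not depend on $L$ or $\delta$. Let $\gamma_j$ be the first minimizer of $W_k:=Z_k+f(k)$ over $0\le k\le j$, and put
$$\mu_j:=-\EE[W_{\gamma_j}],\qquad \Phi:=\sum_{j<n}\EE[\varphi(\gamma_j)],\qquad p_j(K):=\PP[W_{\gamma_j}\ge-c_0s_K].$$
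The sequence $\mu_j$ is non-decreasing and $0\le\mu_j\le m_j$. Let $1\le K\le2n$.

{\it Step 1.} Consider $D:=\min_{K\le k\le K+j}W_k-\min_{0\le k\le K+j}W_k\ge0$. Bounding the first minimum by the value at time $K+\gamma_j\circ\theta^K$ gives
$$\EE[D]\le\mu_{j+K}-\mu_j+K\,\EE[\varphi(\gamma_j)].$$
If $Z_K\ge2c_0s_K$ and $W_{\gamma_j}\circ\theta^K\ge-c_0s_K$, then $D\ge c_0s_K$. So $\EE[D]\ge c_0^2s_Kp_j(K)$ by \eqref{eq:assoc}. Since $\sum_{j<n}(\mu_{j+K}-\mu_j)\le Km_{3n}$, we get
\begin{equation}\label{eq:step1}
\sum_{j<n}p_j(K)\le Cu_K(s_n+\Phi).
\end{equation}

{\it Step 2.} Call $t\ge0$ a $j$-record if $Z_k-Z_t\ge-f(k-t)$ whenever $t\le k\le j$. Let $\mathcal L_j(K)$ be the event that there is a $j$-record $t<K$. By subadditivity, $\gamma_j$ is a $j$-record. We claim that
\begin{equation}\label{eq:step2}
\PP[\mathcal L_j(K)]\le Cp_{j-K}(K),\qquad j\ge K.
\end{equation}
Put $y:=c_0s_K$ and $\rho:=\min\{k\ge1:V_k>y^2/8\}$. Define stopping times of the walk by $\rho_0:=0$ and $\rho_{i+1}:=\rho_i+\rho\circ\theta^{\rho_i}$. Self-intersection numbers are superadditive, so at most $1+8V_K/y^2$ of the $\rho_i$ are smaller than $K$. Let $B$ be the event that there is a $(j-K)$-record $t<\rho$. On $\mathcal L_j(K)$ there is an $i$ with $\rho_i<K$ and $\theta^{\rho_i}\omega\in B$. Hence
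$$\PP[\mathcal L_j(K)]\le\sum_i\PP[\rho_i<K]\,\PP[B]\le C\,\PP[B].$$
By \eqref{eq:doob}, the event $B':=\{J_{\rho-1}\ge-y\}$ satisfies $\PP[B'|S]\ge1/2$. Both $B$ and $B'$ are increasing in $\xi$, so $\PP[B]\le2\PP[B\cap B']$. On $B\cap B'$ we have $W_k\ge-y$ for all $k\le j-K$. This proves \eqref{eq:step2}.

{\it Step 3.} As $K=u_Ks_K\le Cu_Ks_n$, the bounds \eqref{eq:step1} and \eqref{eq:step2} give
\begin{equation}\label{eq:step3}
n\,\PP[\mathcal L_n(K)]\le\sum_{j<n}\PP[\mathcal L_j(K)]\le Cu_K(s_n+\Phi).
\end{equation}
Together with \eqref{eq:phi}, this yields
$$\Phi\le\sum_{K\in\DD,\,K\le2n}\varphi([K/2])\sum_{j<n}\PP[\gamma_j<K]\le C\delta(s_n+\Phi).$$
Fix $\delta$ so small that this forces $\Phi\le s_n$. Then \eqref{eq:step3} gives $\PP[\mathcal L_n(K)]\le Cu_K/u_n$, a bound which is trivial for $K>2n$.

By \eqref{eq:phi} we can choose for $L$ a constant multiple of $l$ such that $f(k)>b_l(k)$ for $k\ge L$. If $t<l$ and $\theta^t\omega\in A_l$, then $\gamma_n\circ\theta^t<L$. So $t+\gamma_n\circ\theta^t$ is an $n$-record smaller than $2L$. This proves (a).

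{\it Step 4.} Let $B_j:=\bigcup_{jl\le t<(j+1)l}\theta^{-t}A_l$ and $r\ge1$. By (a) with $rl$ in place of $l$, a union of $r$ consecutive $B_j$ has probability at most $C\sqrt r\,u_l/u_n$. The $r$ events $B_j\setminus(B_{j+1}\cup\ldots\cup B_{j+r})$, $0\le j<r$, are disjoint and equally likely. Also $E$ is independent of $B_1\cup\ldots\cup B_r$. Therefore
$$\PP[E\cap B_0]\le\big(\PP[E]+1/r\big)\,C\sqrt r\,u_l/u_n,$$
and $r:=\lceil1/\PP[E]\rceil$ gives (b).
\end{proof}

\subsection{Repulsion, and the influence of a part of the scenery}
We first show that a persistent path moves away from the boundary.

\begin{lem}\label{lem:rep}
For all $1\le l\le M\le L$ and $n\ge1$,
$$\PP\big[J_n\ge-s_l,\ Z_k<b_M(k)\text{ for some }k\in[L,n]\big]\le C\frac{u_l}{u_n}\Big(\frac{u_l}{u_M}+\frac Ml\Big(\frac ML\Big)^{1/16}\Big).$$
\end{lem}

\begin{proof}
The event is contained in the union, over $K=2^iL\le n$ with $i\ge0$, of
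$$F_K:=\Big\{J_n\ge-s_l,\ \min_{K\le k\le n}Z_k\le b_M(2K)\Big\}.$$
Let $B:=\{Z_M-J_M>2s_l\}$. Reversing the order of the steps shows that $(\xi_{S_M},\ldots,\xi_{S_1})$ has the law of $(\xi_{S_1},\ldots,\xi_{S_M})$. So $Z_M-J_M$ is distributed as $\max_{0\le k\le M}Z_k$, and Lemma~\ref{lem:window}(a) for $-\xi$ gives $\PP[B^c]\le Cu_l/u_M$. Since $B$ is increasing, \eqref{eq:assoc} yields
$$\PP\big[B^c\cap\theta^{-M}\{J_n\ge-s_l\}\big]\le C\,\frac{u_l}{u_M}\,\frac{u_l}{u_n}.$$
It remains to bound the probability of $F':=B\cap\theta^{-M}F_K$.

Let $t_1<\ldots<t_r$ be the multiples $t$ of $M$ in $[M,K]$ with $\theta^{t-M}\omega\in F'$. The path stays above $Z_{t_i}-s_l$ on $[t_i,t_i+n]$, and it is below $Z_{t_{i+1}}-2s_l$ at some time in $[t_i,t_{i+1}]$. Thus $Z_{t_{i+1}}\ge Z_{t_i}+s_l$. On the other hand, some $k\in[t_1+K,t_1+n]$ satisfies $Z_{t_r}-s_l\le Z_k\le Z_{t_1}+b_M(2K)$. Hence $r\le3b_M(2K)/s_l$. Also $\PP[r\ge1]\le Cu_K/u_n$ by Lemma~\ref{lem:window}(a). Since $\EE[r]=[K/M]\,\PP[F']$,
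$$\PP[F']\le C\frac MK\,\frac{b_M(2K)}{s_l}\,\frac{u_K}{u_n}\le C\frac Ml\Big(\frac MK\Big)^{1/16}\frac{u_l}{u_n}.$$
Summing over $K$ finishes the proof.
\end{proof}

For a finite non-empty set $R\subset\ZZ^d$ let $\xi_R:=(\xi_x)_{x\in R}$ and $Y^R_k:=\sum_{x\in R}\xi_xN_k(x)$. Let $\mathcal N_M(R)$ be the event that
$$|Y^R_k|\le b_M(k)\ \text{ for all }k,\qquad\text{and}\qquad\PP\big[|Y^R_k|\le b_M(k)\text{ for all }k\,\big|\,S\big]\ge1/2.$$
The second condition concerns the walk only. It controls what a fresh scenery on $R$ would contribute.

\begin{lem}\label{lem:infl}
There is a function $\Xi_R\ge0$ of $\xi_R$ with $\EE[\Xi_R^2]\le C|R|$ such that, for all $l,M,n\ge1$,
$$
\text{\rm(a)}\quad\PP[A_l\,|\,\xi_R]\le C\,\frac{u_l+\Xi_R}{u_n},\qquad\qquad
\text{\rm(b)}\quad\PP[A_l\setminus\mathcal N_M(R)]\le C\,\frac{u_l^2+|R|}{u_M\,u_n}.
$$
\end{lem}

\begin{proof}
{\it Step 1.} Let $r:=|R|$. For deterministic $\eta\in\RR^R$ put $Y_k^\eta:=\sum_{x\in R}\eta_xN_k(x)$ and $\nu_K(\eta):=G_K^{-1}\|\max_{k\le K}|Y^\eta_k|\|_{32}$. Write $\xi_x=\xi_x'+\xi_x''$, where $\xi_x'$ is $\xi_x\ind_{|\xi_x|\le\sqrt r}$ minus its mean. Then $\EE|\xi''_x|\le2/\sqrt r$, so $\Xi'':=\sum_{x\in R}|\xi_x''|$ has second moment at most $5r$. By \eqref{eq:mom}, $\nu_K(\xi_R)\le C\,\Xi''+\nu_K(\xi_R')$. By \eqref{eq:doob}, Rosenthal's inequality given $S$, and \eqref{eq:mom},
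$$G_K^{32}\,\EE[\nu_K(\xi_R')^{32}]\le C\,\EE\Big[\Big(\sum_{x\in R}N_K(x)^2\Big)^{16}+r^{15}\sum_{x\in R}N_K(x)^{32}\Big]\le Cr^{16}G_K^{32}.$$
Let $K_0$ be the least $K\in\DD$ with $u_K\ge\sqrt r$, and define
$$\Xi_R:=\sqrt r+\Xi''+\sum_{K\in\DD,\,K\ge K_0}\nu_K(\xi_R')^2/u_K.$$
Then $\|\Xi_R\|_2\le C\sqrt r$.

{\it Step 2.} Fix a value $\eta$ of $\xi_R$ with $\Xi_R(\eta)<\infty$. Conditionally on $\xi_R=\eta$, the pair $(S,Z)$ has the law of $(S,Z^\eta)$, where $Z^\eta:=Z-Y^R+Y^\eta$. Let $L\in\DD$ be minimal with $L\ge l$ and $u_L\ge\Xi_R(\eta)$. Then $u_L\le C(u_l+\Xi_R(\eta))$, and for $K\in\DD$ with $K\ge L$,
$$\nu_K(\eta)\le C\sqrt{u_Lu_K},\qquad\Big\|\sum_{x\in R}N_K(x)^2\Big\|_{16}\le Cu_L^2G_K^2.$$
Fix $c_1>0$ with $4c_1\sum_{i\ge0}2^{-i/4}\le1/2$, and for these $K$ define
$$E_K:=\Big\{\max_{k\le K}|Y^\eta_k|>b_L(K)\Big\}\cup\Big\{\sum_{x\in R}N_K(x)^2>c_1(L/K)^{1/4}b_L(K)^2\Big\}.$$
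This event depends only on $X_1,\ldots,X_K$. Since $b_L(K)=G_Ku_K(L/K)^{1/16}$ and $u_L/u_K\le C(L/K)^{1/4}$, Markov's inequality gives $\PP[E_K]\le C(L/K)^2$.

Let $K^*$ be the least $K\in\DD$, $K\ge L$, such that no $E_{K'}$ with $K'\ge K$ occurs. It is an almost surely finite function of the walk. By the definition of $E_K$ and by \eqref{eq:doob} with $p=2$,
\begin{equation}\label{eq:Kstar}
|Y^\eta|\le Cb_{K^*},\qquad\PP\big[|Y^R|\le Cb_{K^*}\,\big|\,S\big]\ge1/2,
\end{equation}
where the inequalities between functions are meant at all times. Given $S$, the processes $Y^R$ and $Z^\eta$ are independent. Also $\{K^*=K\}\subset E_{K/2}$ for $K>L$. Hence Lemma~\ref{lem:window}(b) gives
\begin{align*}
\PP\big[Z^\eta\ge-b_l\text{ on }[0,n],\,K^*=K\big]&\le2\,\PP\big[Z\ge-Cb_K\text{ on }[0,n],\,K^*=K\big]\\
&\le C\frac LK\frac{u_K}{u_n}\le C\Big(\frac LK\Big)^{1/2}\frac{u_L}{u_n}.
\end{align*}
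Summing over $K\ge L$ gives (a). By \eqref{eq:Kstar}, $\mathcal N_M(R)$ can only fail if $K^*>cM$. The sum over these $K$ is at most $C\min(1,\sqrt{L/M})\,u_L/u_n\le Cu_L^2/(u_Mu_n)$. Integrating over $\eta$ gives (b).
\end{proof}

\subsection{Proof of the lower bound}
Let $a\ge0$ and $n\ge2l$. Given $\FF_l$, the sequence $\theta^l\omega$ is a RWRS whose scenery is prescribed on $R:=R_l-S_l$. The event $\{J_n\ge-a-\Omega_l\}$ implies $J_{n-l}\circ\theta^l\ge-s_L$, where $L\ge l$ is minimal with $s_L\ge a+2\Omega_l$. Here $u_L\le u_ls_L/s_l\le Cu_l(1+a+\Omega_l/s_l)$. So Lemma~\ref{lem:infl}(a), \eqref{eq:mom} and \eqref{eq:ui} give
\begin{equation}\label{eq:L2}
\big\|\PP[J_n\ge-a-\Omega_l\,|\,\FF_l]\big\|_2\le C(1+a)\,u_l\,g_n.
\end{equation}
By the Cauchy-Schwarz inequality and \eqref{eq:ui},
\begin{equation}\label{eq:UI}
\EE[\Omega_l;\ \Omega_l>\lambda s_l,\ J_n\ge-1-\Omega_l]\le\epsilon(\lambda)\,l\,g_n,
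\end{equation}
where $\epsilon(\lambda)$ does not depend on $l,n$ and tends to $0$ as $\lambda\to\infty$.

Put $D_{l,n}:=\min_{l\le k\le n}Z_k-J_n$. Then $0\le D_{l,n}\le\Omega_l$, and $D_{l,n}>0$ implies $J_n\ge-\Omega_l$. Moreover $\EE[D_{l,n}]=m_n-m_{n-l}\ge lg_n$. Choosing $\lambda$ with $\epsilon(\lambda)\le1/2$, we get $\lambda s_l\PP[D_{l,n}>0]\ge lg_n/2$. Thus
\begin{equation}\label{eq:lower}
\PP[D_{l,n}>0]\ge c\,u_l/u_n,\qquad n\ge2l.
\end{equation}
As $D_{1,n}=I_n^+$, it follows that $\PP[J_n\ge0]\asymp1/u_n$. By \eqref{eq:assoc}, $\PP[I_n\ge x]\ge\PP[\xi_0\ge x]\,\PP[J_{n-1}\ge0]$, and the left side vanishes if $\PP[\xi_0\ge x]=0$. So only the existence of the limit remains to be shown.

\subsection{Limit measures}
Put $\PP_n:=\PP/g_n$, $I:=\inf_{k\ge1}Z_k$, $J:=\inf_{k\ge0}Z_k$ and $D_l:=\inf_{k\ge l}Z_k-J$. Call a function or an event {\it local} if it is $\FF_l$-measurable for some $l$. For a measure $Q$ we write $Q[\phi;A]:=\int_A\phi\,\dd Q$.

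{\it Step 1: Repulsion from a fixed level.} Let $\bar N_k:=1+N_k(0)+N_k(S_1)$. For all $a,\lambda\ge0$,
\begin{equation}\label{eq:R}
\lim_{L\to\infty}\limsup_{n\to\infty}\PP_n\big[J_n\ge-a,\ Z_k<\lambda\bar N_k\text{ for some }k\in[L,n+1]\big]=0.
\end{equation}
To see this, fix $l$ with $s_l\ge a$. By Lemma~\ref{lem:rep}, letting $L\to\infty$ and then $M\to\infty$, we may assume $Z_k\ge b_l(k)$ on $[L,n]$. We may also assume $Z_{n+1}\ge b_l(n)/2$, because $\PP[|\xi_0|>b_l(n)/2]\le Cn^{-7/8}=o(g_n)$. Then the event in \eqref{eq:R} forces $\lambda\bar N_K>cb_l(K)$ for some $K\in\DD$ with $K\ge L$. This event of the walk has probability $O(K^{-6})$, since $\|\bar N_K\|_{32}\le CG_K$. By Lemma~\ref{lem:window}(b), its intersection with $A_K$ has $\PP_n$-measure $O(K^{-3}u_K)$. Summing over $K$ proves \eqref{eq:R}.

{\it Step 2: Construction.} By \eqref{eq:L2}, every sequence of horizons $n\to\infty$ has a subsequence along which $g_n^{-1}\PP[J_n\ge-a|\FF_l]$ converges weakly in $L^2$ for all $a,l\in\NN$. Kolmogorov's extension theorem gives finite measures $Q_a$ on $(\ZZ^d\times\RR)^{\NN}$ with $Q_a[\phi]=\lim\PP_n[\phi;J_n\ge-a]$ for bounded local $\phi$. By \eqref{eq:R}, on $\{J_n\ge-a\}$ a condition $I_n\ge x$ can be replaced by the local condition $I_L\ge x$, with an error that vanishes as $n\to\infty$ and then $L\to\infty$. So $Q_a$ is the restriction of $Q_{a+1}$ to $\{J\ge-a\}$. The $Q_a$ therefore increase to a $\sigma$-finite measure $Q$ carried by $\{J>-\infty\}$, and along the subsequence
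\begin{equation}\label{eq:lim}
Q[\phi;I\ge x]=\lim\PP_n[\phi;I_n\ge x],\qquad x\in\RR,\ \phi\text{ bounded and local}.
\end{equation}
We call such a $Q$ a {\it limit measure}. It has the following properties.
\begin{itemize}
\item[(Q1)] $Z_k\to\infty$ $Q$-almost everywhere. Lemmas~\ref{lem:rep} and~\ref{lem:infl}(b) hold for $Q$, with infinite horizon, with $1$ in place of $u_n$, and with $\{J\ge-s_l\}$ in place of $A_l$.
\item[(Q2)] $Q[D_l;\Omega_l>\lambda s_l]\le\epsilon(\lambda)\,l$, and $Q[D_1]=1$.
\end{itemize}
Indeed, the exceptional events in \eqref{eq:R} and in the two lemmas are increasing unions of local events, so \eqref{eq:lim} gives (Q1). For the bound in (Q2), use $D_l\le\Omega_l\ind_{J\ge-\lceil\Omega_l\rceil}$, split according to $\lceil\Omega_l\rceil$, and apply \eqref{eq:lim}, Fatou's lemma and \eqref{eq:UI}. Finally, $D_1=I^+$ and $\int_0^\infty\PP_n[I_n\ge x]\,\dd x=1$. The tails of these integrals are uniformly small by \eqref{eq:UI} with $l=1$, so $Q[D_1]=1$.

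{\it Step 3: Invariance.} We glue two sequences $\omega,\omega'$ as follows. The sequence $\omega\oplus_l\omega'$ consists of the first $l$ terms of $\omega$ followed by $\omega'$, with one change: whenever the resulting walk returns to a site $S_i$ with $1\le i\le l$, the increment of $Z$ is replaced by the $i$-th increment in $\omega$. For a measure $Q$, let $\Theta_lQ$ be the image of $\PP\otimes Q$ under $\oplus_l$, and let $\theta Q$ be the image of $Q$ under $\theta$. Then $\Theta_l\PP=\PP$ and $\Theta_l=\Theta_1^l$. We claim that every limit measure satisfies
\begin{equation}\label{eq:inv}
\theta Q=Q,\qquad\Theta_1Q=Q.
\end{equation}

Let $\omega_0,\omega'$ be independent RWRS, let $\xi'$ be the scenery of $\omega'$, and put $\omega:=\omega_0\oplus_1\omega'$ and $\omega'':=\theta\omega$. Each of $\omega,\omega',\omega''$ has law $\PP$. With $\zeta:=|Z_1|+|\xi'_0|$, any two of $Z_{k+1},Z'_k,Z''_k$ differ by at most
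$$\zeta N_{k+1}(S_1)=\zeta(1+N'_k(0))=\zeta(1+N''_k(0)).$$
Let $\hat\omega,\check\omega$ be any two of the three copies. Each of $Z_1$ and $\xi_0'$ is either independent of $\hat\omega$, or its first increment, or its scenery at the origin. So Lemma~\ref{lem:window}(a), \eqref{eq:L2} and Lemma~\ref{lem:infl}(a) with $R=\{0\}$ show that $\PP_n[\zeta>\lambda,\hat J_n\ge-a]\to0$ as $\lambda\to\infty$, uniformly in $n$. Combined with \eqref{eq:R}, this gives
\begin{align}
\lim_{L\to\infty}\limsup_{n\to\infty}\PP_n\big[\hat J_n\ge-a,\ \check Z_k<0\text{ for some }k\in[L,n]\big]&=0,\label{eq:T1}\\
\lim_{a'\to\infty}\limsup_{n\to\infty}\PP_n\big[\hat J_n\ge-a,\ \check J_n<-a'\big]&=0.\label{eq:T2}
\end{align}
For \eqref{eq:T2} we also used that $\check J_L\ge\hat J_n-\zeta(L+1)$ when $L<n$.

Now take $(\hat\omega,\check\omega)=(\omega,\omega'')$ and $\check Q:=\theta Q$, or $(\hat\omega,\check\omega)=(\omega',\omega)$ and $\check Q:=\Theta_1Q$. By \eqref{eq:T1} and \eqref{eq:lim}, for a local event $F$, the quantity $\PP_n[\check\omega\in F,\check J_n\ge-a,\hat J_n\ge-a']$ converges to its infinite-horizon analogue in which $\hat\omega$ has distribution $Q$. Let $a'\to\infty$, using \eqref{eq:T2} with the roles of the copies exchanged. We obtain $Q[F,J\ge-a]=\check Q[F,J\ge-a]$. By \eqref{eq:T2} again, $\check Q$ is carried by $\{J>-\infty\}$. This proves \eqref{eq:inv}.

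\subsection{Uniqueness of the limit measure}
Let $Q,Q'$ be limit measures. By \eqref{eq:lim}, the theorem follows once we show $Q=Q'$. Let $\underline Q:=Q\wedge Q'$, $Q_+:=Q-\underline Q$ and $Q_-:=Q'-\underline Q$. The measures $Q_+$ and $Q_-$ are mutually singular.

{\it Step 1: $Q_\pm$ satisfy \eqref{eq:inv}.} Clearly $\theta\underline Q\le\underline Q$ and $\Theta_1\underline Q\le\underline Q$. The measure $\nu:=\underline Q-\theta\underline Q$ satisfies $\sum_{t\ge0}\theta^t\nu\le\underline Q$. Hence
$$\int\#\{t\ge0:J\circ\theta^t=0\}\,\dd\nu\le Q[J=0]<\infty.$$
The integrand is infinite when $Z_k\to\infty$, so $\nu=0$ by (Q1).

Next, $\Pi:=\theta\Theta_1$ overwrites the scenery at the origin by a fresh value, so $\Pi^2=\Pi$. Write $\underline Q=\Theta_1\underline Q+\nu'$ and apply $\Pi\theta$. This gives $\Pi\underline Q=\Pi\underline Q+\Pi\theta\nu'$. Since $\Pi\underline Q\le\underline Q$ is $\sigma$-finite and $\Pi\theta$ preserves total mass, $\nu'=0$. Thus $\underline Q$, and with it $Q_\pm$, satisfies \eqref{eq:inv}.

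{\it Step 2: $Q_\pm$ have mass on every scale.} By (Q2), $Q_+[D_1]=Q_-[D_1]=:\kappa$. As $D_l=\sum_{t<l}D_1\circ\theta^t$, we have $Q_\pm[D_l]=\kappa l$. Since $D_l\to\infty$ almost everywhere, $\kappa=0$ implies $Q_\pm=0$, as desired.

Assume from now on that $\kappa>0$. Choose $\lambda\ge1$ with $\epsilon(\lambda)\le\kappa/2$. By (Q2),
$$\kappa l/2\le Q_\pm[D_l;\Omega_l\le\lambda s_l]\le\lambda s_l\,Q_\pm[J\ge-\lambda s_l].$$
Applying this to $[l/\lambda^2]$ in place of $l$, we find $\kappa'>0$ such that
\begin{equation}\label{eq:mass}
Q_\pm[J\ge-s_l]\ge2\kappa'u_l\qquad\text{for all large }l.
\end{equation}

{\it Step 3: Choice of the pieces.} The number of sites visited during $(K,2K]$ is independent of $\FF_K$. Hence
$$\EE[|R_l|;J_l\ge0]\le1+\sum_{K\in\DD,\,K<l}\EE|R_K|\;\PP[J_K\ge0]\le Cu_l.$$
Recall that $\PP[J_l\ge0]\ge c/u_l$, and that the second condition in $\mathcal W_l(\Lambda)$ fails with probability $o(1/u_l)$. So we can fix $\Lambda$ such that
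\begin{equation}\label{eq:inner}
\PP[\mathcal W_l(\Lambda),\,J_l\ge0]\ge c/u_l\qquad\text{for all large }l.
\end{equation}
Put
$$\Gamma_R:=\{J\ge-s_l\}\cap\mathcal N_M(R)\cap\{Z_k\ge2b_M(k)\text{ for all }k\ge L\}.$$
Take for $M$, and then for $L$, a sufficiently large constant multiple of $l$. We use \eqref{eq:mass} and (Q1), applying Lemma~\ref{lem:rep} with $2^{16}M$ in place of $M$. This gives, for all large $l$,
\begin{equation}\label{eq:outer}
Q_\pm[\Gamma_R]\ge\kappa'u_l\qquad\text{whenever }|R|\le\Lambda u_l^2.
\end{equation}
Finally, fix $\lambda'$ independent of $l$ with $\lambda's_l\ge s_l+2b_M(L)$.

{\it Step 4: Gluing.} Since $\Theta_lQ_\pm=Q_\pm$, the finite measure $Q_\pm[\,\cdot\,,J=0]$, restricted to $\FF_l$, has the $\PP$-density
$$h_l^\pm(\omega):=Q_\pm\big[\{\omega':J(\omega\oplus_l\omega')=0\}\big].$$
Fix the first $l$ steps of the walk in $\omega$ such that $\mathcal W_l(\Lambda)$ holds. Let $R:=R_l-S_l$ and $\eta_x:=\xi_{S_l+x}$ for $x\in R$. Then
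$$Z_{l+k}(\omega\oplus_l\omega')=Z_l(\omega)+Z_k(\omega')-Y_k^R(\omega')+Y_k^\eta(\omega').$$
This is non-negative for all $k\ge0$ if $Z_l(\omega)\ge\lambda's_l$, $\omega'\in\Gamma_R$ and $Y^\eta(\omega')\ge-b_M$. Define
$$q_\pm(\eta):=Q_\pm[\Gamma_R,\ Y^\eta\ge-b_M]\big/Q_\pm[\Gamma_R]\in[0,1].$$
These functions are increasing in $\eta$. By Fubini's theorem and the second condition in $\mathcal N_M(R)$, their means are at least $1/2$. By \eqref{eq:outer},
$$h_l^+\wedge h_l^-\ge\kappa'u_l\;q_+(\eta)\,q_-(\eta)\,\ind_{Z_l\ge\lambda's_l}\,\ind_{J_l\ge0}.$$
The last four factors are non-negative and increasing in the scenery. Harris' inequality, \eqref{eq:clt} and \eqref{eq:inner} give
$$\liminf_{l\to\infty}\EE[h_l^+\wedge h_l^-]\ge\tfrac14\kappa'c(\lambda',\Lambda)\liminf_{l\to\infty}u_l\,\PP[\mathcal W_l(\Lambda),J_l\ge0]>0.$$
On the other hand, $\EE[h_l^+\wedge h_l^-]\le Q_+[F,J=0]+Q_-[F^c,J=0]$ for every $F\in\FF_l$. As $Q_+$ and $Q_-$ are mutually singular, a suitable local $F$ makes the right side arbitrarily small. This contradiction shows that $\kappa=0$, and Theorem~\ref{thm:rwrs} is proved. \qed

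\section{Proof of Theorem~\ref{thm:gauss}}\label{sec:gauss}
This section does not use the results or the notation of Section~\ref{sec:rwrs}. The indices $K,L$ run over $\DD$. We put $B_K:=\{K,\ldots,2K-1\}$ and $d(j,k):=\min(j/k,k/j)$.

\subsection{Frequency bands and verification of Lemma~\ref{lem:max}}
Let $\rho$ be the spectral measure of $(X_i)$ on $[-\pi,\pi]$. Then
$$\sigma_k^2=\int\frac{|e^{ik\lambda}-1|^2}{|e^{i\lambda}-1|^2}\,\rho(\dd\lambda),\qquad\text{hence}\qquad\rho(|\lambda|\le\pi/k)\le C\sigma_k^2/k^2.$$
So $\rho(\{0\})=0$. Since $\sigma_k$ is unbounded, $\rho$ has infinite support, and $(Z_1,\ldots,Z_n)$ is non-degenerate.

Let $V^K$, $K\in\DD$, be independent centered stationary Gaussian sequences, where $V^K$ has spectral measure $|e^{i\lambda}-1|^{-2}\rho(\dd\lambda)$ restricted to $\pi/(2K)<|\lambda|\le\pi/K$. We may assume $Z=\sum_KZ^K$ with $Z_k^K:=V_k^K-V_0^K$. By the bound on $\rho$ and \eqref{eq:potter}, $\|V_0^K\|_2\le C\sigma_K$ and
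\begin{equation}\label{eq:band}
\|Z_k^K\|_2\le C\sigma_K\min(k/K,1)\le C\sigma_k\,d(k,K)^\eps.
\end{equation}
Let $Z'$ and $Z''$ each be the sum of some of the $Z^K$. Then
\begin{equation}\label{eq:cov}
|\Cov(Z_j',Z_k'')|\le C\sigma_j\sigma_k\,d(j,k)^{\eps/2}.
\end{equation}
Also $\|Z'_j-Z'_k\|_2\le\sigma_{|j-k|}$. So for $0<t\le1$ the block $B_K$ is covered by $Ct^{-1/\eps}$ balls of radius $t\sigma_K$ in this metric, and Dudley's entropy bound \cite{Du} gives
\begin{equation}\label{eq:dudley}
\EE\Big[\max_{k\in B_K}|Z_k'|\Big]\le C\Big(\sigma_K\max_{k\in B_K}\|Z_k'\|_2\Big)^{1/2}.
\end{equation}
In particular $m_n\asymp\sigma_n$, and $g_n\asymp\sigma_n/n$ by Lemma~\ref{lem:max}. Under \eqref{eq:lrd}, $(Z_{[nt]}/\sigma_n)_t$ converges weakly to $B^H$ \cite[Lemma 5.1]{Ta}, and $J_n/\sigma_n$ is bounded in $L^2$ by Gaussian concentration. Hence $g_n\sim H\,\EE[\sup_{[0,1]}B^H]\,\sigma_n/n$. It remains to prove that \eqref{eq:main} exists in $(0,\infty)$.

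As a substitute for positive correlations we use the independent variables $\eta_K:=-2V_0^K/\sigma_K$. Their variances are bounded, and
$$e_K(k):=\Cov(\eta_K,Z_k)=\Var(Z_k^K)/\sigma_K\ge0.$$
By \eqref{eq:band} and $\sum_K\Var(Z_k^K)=\sigma_k^2$, there is a constant $A$ such that
\begin{equation}\label{eq:e}
e_K(k)\le C\sigma_k\,d(k,K)^\eps,\qquad\sum_{K:\,d(k,K)\ge1/A}e_K(k)\ge c\sigma_k.
\end{equation}
For finitely supported $\nu\ge0$, Bessel's inequality and \eqref{eq:e} yield
\begin{equation}\label{eq:coercive}
\Var\Big(\sum_k\nu(k)Z_k\Big)\ge c\sum_K\Big(\sum_k\nu(k)e_K(k)\Big)^2\ge c\sum_K\Big(\sum_{k\in B_K}\nu(k)\sigma_k\Big)^2.
\end{equation}

\subsection{The cost of moving the boundary}
For $f\in\RR^n$ let $p(f):=\PP[Z_k\ge f(k),\,1\le k\le n]$, and let $\PP_f$ be $\PP$ conditioned on this event. We use three facts about Gaussian measures conditioned on convex sets.
\begin{itemize}
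\item The function $\log p$ is concave (Pr\'ekopa's theorem, see \cite{BL}).
\item If $W$ is a centered vector, jointly Gaussian with $Z$, and $\Psi$ is convex, then $\EE_f[\Psi(W-\EE_fW)]\le\EE[\Psi(W)]$ (Harg\'e \cite[Theorem 1.1]{Ha}).
\item A $1$-Lipschitz function of a standard Gaussian vector conditioned on a convex set has variance at most $1$ (Brascamp and Lieb \cite{BL}).
\end{itemize}
Put $\nu_f(k):=-\partial\log p(f)/\partial f(k)\ge0$ for $k\le n$, and $\nu_f(k):=0$ for $k>n$. For a centered real $W$ jointly Gaussian with $Z$, differentiating the Cameron-Martin formula gives
\begin{equation}\label{eq:mean}
\EE_f[W]=\sum_k\Cov(W,Z_k)\,\nu_f(k).
\end{equation}
For fractional Brownian motion, the next estimate corresponds to \cite[Lemma 2.2]{HN}. That proof also uses Harg\'e's inequality and variables that are positively correlated with the whole path. It depends on a positivity property of the explicit covariance, which we replace by \eqref{eq:coercive}.

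\begin{lem}\label{lem:contact}
If $f(k)\le\Lambda\sigma_k$ for all $k\le n$, then $\alpha_K:=\sum_{k\in B_K}\nu_f(k)\sigma_k\le C_\Lambda$ for all $K$, with $C_\Lambda$ independent of $n$ and $f$.
\end{lem}

\begin{proof}
Write $\nu=\nu_f$ and $\mu(k):=\EE_f[Z_k]$. By Harg\'e's inequality and \eqref{eq:dudley}, with $\PP_f$-probability at least $1/2$ we have $Z_k\ge\mu(k)-C\sigma_k$ for all $k\in B_K$. Let $v:=(\mu-C\sigma-f)^+\ind_{B_K}$. By concavity, $1/2\le p(f+v)/p(f)\le\exp(-\sum_k\nu(k)v(k))$. Therefore
\begin{equation}\label{eq:block}
\sum_{k\in B_K}\nu(k)\mu(k)\le\log2+(C+\Lambda)\alpha_K.
\end{equation}
Fix $K_0\in\DD$ and $\gamma>0$, and put $w(k):=w_K:=d(K,K_0)^\gamma$ for $k\in B_K$. By \eqref{eq:mean} and symmetrization,
\begin{align*}
\sum_kw(k)^2\nu(k)\mu(k)&=\Var\Big(\sum_kw(k)\nu(k)Z_k\Big)\\
&\quad+\frac12\sum_{j,k}(w(j)-w(k))^2\nu(j)\nu(k)\Cov(Z_j,Z_k).
\end{align*}
By \eqref{eq:coercive}, the variance is at least $c\sum_Kw_K^2\alpha_K^2$. We have $(w_K-w_L)^2\le w_Kw_L(d(K,L)^{-\gamma}-1)$. So, by \eqref{eq:cov} and the Cauchy-Schwarz inequality, the last term is at most
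$$C\sum_{i\ge0}(2^{\gamma i}-1)2^{-\eps i/2}\,\sum_Kw_K^2\alpha_K^2$$
in absolute value. Fix $\gamma$ so small that this is at most half of the lower bound for the variance. Then \eqref{eq:block} gives $\sum_Kw_K^2\alpha_K^2\le C_\Lambda\sum_Kw_K^2(1+\alpha_K)$. The left side is finite and $\sum_Kw_K^2\le C$. Hence $\alpha_{K_0}^2\le\sum_Kw_K^2\alpha_K^2\le C_\Lambda$.
\end{proof}

If $v\ge0$ and $f+v\le\Lambda\sigma$, integrating along the segment from $f$ to $f+v$ gives
\begin{equation}\label{eq:shift}
\frac{p(f+v)}{p(f)}\ge\exp\Big(-C_\Lambda\sum_K\max_{k\in B_K}\frac{v(k)}{\sigma_k}\Big).
\end{equation}
For a constant boundary $y$ we write $p_n(y):=\PP[I_n\ge y]$ and $\PP_y$. As $\sum_K1/\sigma_K<\infty$, \eqref{eq:shift} shows that $p_n(y)\asymp p_n(0)$ for each fixed $y$. By \eqref{eq:mean}, \eqref{eq:cov}, Lemma~\ref{lem:contact} and Harg\'e's inequality, $\EE_0[Z_1^2]\le C$. So $p_n(y)/p_n(0)\le\min(1,C/y^2)$ for $y>0$. Since $g_n=\int_0^\infty p_n(y)\,\dd y$, dominated convergence reduces the theorem to the convergence of $p_n(x')/p_n(x)$ for all $x<x'$.

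\subsection{Existence of the limit}
Fix $x<x'$ and let $y\in\{x,x'\}$. Constants may now depend on $x$ and $x'$. On each scale $l\in\DD$ we construct a cut-off function under which high and low frequencies decouple. We then average over many scales.

{\it Step 1: The cut-off.} Let $Z^{(1)}:=\sum_{K<l}Z^K$ and $Z^{(2)}:=\sum_{K\ge l}Z^K$. Put $\mathcal E_k:=Z^{(2)}_k$ for $k<l$ and $\mathcal E_k:=Z_k^{(1)}$ for $k\ge l$. By \eqref{eq:mean}, \eqref{eq:band} and Lemma~\ref{lem:contact}, $|\EE_y[Z_k^K]|\le C\|Z_k^K\|_2$. Summing over bands gives
\begin{equation}\label{eq:cross}
\|\mathcal E_k\|_2+|\EE_y[\mathcal E_k]|\le C\sigma_k\,d(k,l)^\eps.
\end{equation}
Harg\'e's inequality and \eqref{eq:dudley} then give $\EE_y[\max_{k\in B_K}|\mathcal E_k|]\le C\sigma_Kd(K,l)^{\eps/2}$. Let $\delta:=\eps/4$ and
$$W:=\sum_Kd(K,l)^\delta\eta_K,\qquad h^{(i)}(k):=\Cov(W,Z_k^{(i)})\ge0,\qquad h:=h^{(1)}+h^{(2)}.$$
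Then $\EE[W^2]\le C$, and $h(k)\asymp\sigma_kd(k,l)^\delta$ by \eqref{eq:e}. Using \eqref{eq:mean}, Lemma~\ref{lem:contact} and Harg\'e's inequality for $W$, we obtain for all $r\ge1$
\begin{equation}\label{eq:sup}
\EE_y|W|\le C,\qquad\EE_y\Big[\sup_{k:\,d(k,l)\le1/r}\frac{|\mathcal E_k|}{h(k)}\Big]\le Cr^{-\delta}.
\end{equation}
So there is $C_1\ge1$, independent of $l,n,y$, such that $\mathcal G:=\{|W|\le C_1,\ |\mathcal E|\le C_1h\}$ has $\PP_y[\mathcal G]\ge1/2$. Put $t:=2C_1+6$ and
$$\beta:=\tfrac t2(h^{(1)}-h^{(2)}),\qquad Y^{(1)}:=Z^{(1)}-\beta,\qquad Y^{(2)}:=Z^{(2)}+\beta.$$
Under $\PP$, the processes $Y^{(1)}$ and $Y^{(2)}$ are independent, and their sum is $Z$.

Let $r$ be large. Take $l\ge l_0(r)$ so large that $h(k)\ge|x|+|x'|$ for all $k\ge l/r$, and let $n\ge rl$. With $\mathcal I:=\{k:l/r<k<rl\}$ define
$$\chi_l:=\prod_{i=1}^2\min\Big\{1,\ \min_{k\in\mathcal I}\big(Y_k^{(i)}/h(k)-1\big)^+\Big\}.$$
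On $\mathcal G\cap\{I_n\ge y\}$ we have $Z^{(i)}\ge-(C_1+1)h$ on $\mathcal I$ for $i=1,2$. Adding $th^{(i)}$ to $Z^{(i)}$ preserves $I_n\ge y$ and turns $Y^{(i)}$ into $Z^{(i)}+th/2$, which is at least $2h$ on $\mathcal I$. So $\chi_l=1$ after this shift. By the Cameron-Martin formula,
$$\EE[\chi_l;I_n\ge y]\ge\EE\big[e^{-tW-t^2\EE[W^2]/2};\ \mathcal G,\ I_n\ge y\big].$$
Therefore, with $c$ independent of $r,l,n$,
\begin{equation}\label{eq:chi}
\EE_y[\chi_l]\ge c.
\end{equation}

{\it Step 2: Factorization.} Consider
$$\mathcal B_y:=\{Y_k^{(1)}\ge y\text{ for all }k\ge1\}\cap\{Y^{(2)}_k\ge0\text{ for }1\le k\le n\}\subset\{I_n\ge y\}.$$
By \eqref{eq:sup} and \eqref{eq:shift}, outside an event of $\PP_y$-probability at most $Cr^{-\delta}$, every $k\notin\mathcal I$ satisfies $|\mathcal E_k|\le h(k)$ and, if $k\le n$, also $Z_k\ge y+th(k)$. We claim that then $\chi_l>0$ implies $\mathcal B_y$.

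For $k\in\mathcal I$ we have $Y_k^{(i)}>h(k)\ge|y|$. For $k\notin\mathcal I$ and $r$ large, \eqref{eq:cross} gives $\Cov(W,\mathcal E_k)\le h(k)/4$. Thus $th/4\le|\beta|\le th/2$ off $\mathcal I$, with $\beta>0$ to the left of $\mathcal I$ and $\beta<0$ to the right. Recall that $t\ge8$. To the left, $Y^{(2)}=\mathcal E+|\beta|\ge0$ and $Y^{(1)}=Z-\mathcal E-|\beta|\ge y$. To the right, $Y^{(1)}=\mathcal E+|\beta|\ge h\ge y$, and $Y^{(2)}=Z-\mathcal E-|\beta|\ge y+h\ge0$ up to time $n$. This proves the claim.

In view of \eqref{eq:chi}, it follows that $\EE_y[\chi_l]=(1+O(r^{-\delta}))\,\EE[\chi_l;\mathcal B_y]/p_n(y)$. By independence, $\EE[\chi_l;\mathcal B_y]=a_l(y)\,c_{l,n}$, where $a_l(y)$ does not depend on $n$ and $c_{l,n}$ does not depend on $y$. Both depend on $r$, and both are positive by \eqref{eq:chi}. Hence, uniformly in $l$ and $n$,
\begin{equation}\label{eq:factor}
\frac{\EE_{x'}[\chi_l]}{\EE_x[\chi_l]}=\big(1+O(r^{-\delta})\big)\,\frac{a_l(x')}{a_l(x)}\,\frac{p_n(x)}{p_n(x')}.
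\end{equation}

{\it Step 3: Averaging.} Fix $N$ consecutive elements $l\ge l_0(r)$ of $\DD$, let $n$ be large, and put
$$\Psi:=\frac1N\sum_l\frac{\chi_l}{\EE_x[\chi_l]},\qquad\text{so that }\EE_x[\Psi]=1.$$
Represent $Z_1,\ldots,Z_n$ and the finitely many Gaussian variables entering $\Psi$ as linear forms in one standard Gaussian vector. Almost everywhere, $\nabla\chi_l$ is a combination of at most two of the forms $Z_k^{(i)}/h(k)$, $k\in\mathcal I$, with coefficients in $[0,1]$. So \eqref{eq:cov} gives $|\langle\nabla\chi_l,\nabla\chi_{l'}\rangle|\le C_r\,d(l,l')^{\eps/2}$. With \eqref{eq:chi} we get $|\nabla\Psi|^2\le C_r/N$. By the Brascamp-Lieb inequality, the variance of $\Psi$ under $\PP_x$ is at most $C_r/N$.

Since $\PP_{x'}\le C\,\PP_x$, this implies $|\EE_{x'}[\Psi]-1|\le C_r/\sqrt N$. Averaging \eqref{eq:factor} over $l$, we obtain for large $N$
$$\frac{p_n(x')}{p_n(x)}=\big(1+O(r^{-\delta})\big)\big(1+O(C_r/\sqrt N)\big)\,\frac1N\sum_l\frac{a_l(x')}{a_l(x)}.$$
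The last average does not depend on $n$. Letting $n\to\infty$, then $N\to\infty$, then $r\to\infty$, we see that the limit superior and the limit inferior of $p_n(x')/p_n(x)$ coincide. Theorem~\ref{thm:gauss} is proved. \qed

\section{Proof of Theorem~\ref{thm:further}}\label{sec:further}
We return to the notation of Section~\ref{sec:rwrs}. After the change of sign, $\tau_T$ is the first minimizer, and we must show $\PP[\tau_T<l]\asymp u_l/u_T$. For $2l\le T$,
$$\{D_{l,T}>0\}\subset\{\tau_T<l\}\subset\bigcup_{0\le t<l}\theta^{-t}\{J_{T-l}\ge0\},$$
so the claim follows from \eqref{eq:lower} and Lemma~\ref{lem:window}(a). For $T/2<l\le T$ both sides are of order one, by monotonicity in $l$. Finally, \eqref{eq:lim} holds along the full sequence, because the limit measure $Q$ is unique. Thus $\PP[F\,|\,I_T\ge-a]\to Q[F,I\ge-a]/Q[I\ge-a]$ for every local event $F$. \qed

\end{document}
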